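# Hilbert space completions and diffeomorphism covariance of non-unitary vertex operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary vertex operator algebra $V$ of central charge $c\in\mathbb C$ and a positive-energy $V$-module $W$, we construct a Hilbert space completion of $W$ on which the Virasoro algebra integrates to a projective representation of the universal cover of $\mathrm{Diff}_+(S^1)$ by bounded operators. Neither unitarity nor semisimplicity is assumed. The smeared vertex operators act on a common invariant domain and are local and diffeomorphism covariant. In particular, every irreducible Harish-Chandra module of the Virasoro algebra comes from a representation on a Hilbert space. The representations are continuous in the $C^s$ topology for all $s>2$. When $c\notin[0,\infty)$, no representation on a Banach space can be continuous for any $s<2$.

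## 0 Introduction

This paper solves the integration problem for non-unitary positive-energy representations of the Virasoro algebra. We show that they integrate to the diffeomorphism group of the circle on Hilbert spaces, and that every vertex operator algebra is covariant under this group.

Every Harish-Chandra module of a real reductive group, unitary or not, is the space of $K$-finite vectors of a representation on a Hilbert space (see [Wa]). For the Virasoro algebra, Goodman and Wallach proved this for unitary modules [GW] (see also [TL]). The later work on Hilbert spaces also assumes unitarity: Sobolev diffeomorphisms [CDIT], thin annuli [HT] and covariance of vertex operators [CKLW].

Without unitarity, the closest earlier results are the following.

- Neretin [N] integrated irreducible highest weight modules on locally convex spaces obtained from Fock spaces. His operators are in general unbounded on the Fock Hilbert space.
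- Kirillov and Yuriev [K], [KY] realized highest weight modules by functions of univalent maps.
- Carpi, Raymond, Tanimoto and Tener [CRTT] attached Wightman fields to non-unitary vertex algebras and proved Möbius covariance.

As far as we know, the existence of bounded operators was open even for the non-unitary minimal models, and even on a Banach space. So was diffeomorphism covariance for a general vertex operator algebra.

Our method comes from Huang [H2], [H3]. He regards a vector as a function on a moduli space of surfaces with parametrized boundary, namely its amplitude, and completes the module using suprema of such functions. Sewing then becomes continuous. In this way he obtains actions of annuli and pairs of pants on locally convex spaces. Diffeomorphisms are not among his annuli, and his seminorms keep away from degenerate surfaces.

We instead take one supremum over *all* annuli, however thin. Distortion theorems make it finite, and Nehari's bound on the Schwarzian derivative makes the conformal anomaly bounded. This gives a Banach space with an action of the diffeomorphism group. We then replace the supremum by an $L^2$ norm over annuli of width zero, distributed according to Werner's measure on self-avoiding loops [We]. The main result is Theorem 5.1.

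The use of measures on univalent maps to obtain *unitary* representations was proposed by Airault and Malliavin [AM]. Integration by parts and quasi-invariance for loop measures were developed in [CP], [GQW], [BJ] and [FS]. Proposition 4.2 is a formula of this known type, and we prove it in the form that we need. What we add is its application to arbitrary modules, which works because the logarithmic derivative of the measure and the anomaly of the module are both bounded.

The Banach completion is constructed in Section 1. Diffeomorphisms are treated in Section 2 and smeared vertex operators in Section 3. Section 4 constructs the Hilbert space. Section 5 contains the main theorem and its consequences, and Section 6 shows that the exponent $2$ is optimal.

## 1 A Banach completion of a positive-energy module

Let $(V,Y,\mathbf 1,\omega)$ be a vertex operator algebra of central charge $c$. We write $Y(a,z)=\sum a_{(n)}z^{-n-1}$ and $T(z)=Y(\omega,z)=\sum L_nz^{-n-2}$.

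A *positive-energy module* is a weak $V$-module $W=\bigoplus_{n\ge0}W(n)$ with the following properties.

1. Each $W(n)$ is finite-dimensional, and $a_{(k)}W(n)\subset W(n+\mathrm{wt}\,a-k-1)$.
2. If $d$ acts on $W(n)$ by $n$, then $Z=L_0-d$ satisfies a nonzero polynomial equation.

The operator $Z$ commutes with all modes. After a shift of degrees, $V$ itself and all finitely generated grading-restricted generalized modules are examples. Taking for $V$ the universal Virasoro vertex operator algebra, we obtain all highest weight modules of the Virasoro algebra and their finite iterated extensions of central charge $c$.

We shift the grading on the generalized eigenspaces of $Z$ so that its eigenvalues are distinct modulo $\mathbb Z$. Put $\mathcal Z=\mathbb C[Z]$ and $\overline W=\prod W(n)$, with projections $P_n$. Let $|\cdot|_n$ be the norm on $W(n)$ for which a Jordan basis of $Z$ is orthonormal. Each element of $\mathcal Z$ is then bounded uniformly in $n$.

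We recall the action of coordinate changes ([H1], [FB]). Sending $z\partial_z$ to $d$ and $z^{j+1}\partial_z$ to $L_j$ for $j\neq0$ gives two representations, both denoted by $U$. The group of series $f=\lambda z+O(z^2)$ acts on $W$, and the group of series $g=\rho z+b_0+b_1z^{-1}+\cdots$ acts on $\overline W$. On $V$ we use $d=L_0$. With $f_z(y)=f(z+y)-f(z)$, we have

$$U(f)Y(a,z)U(f)^{-1}=Y(U(f_z)a,f(z)),\tag{1.1}$$

and the same formula holds for $g$, expanded at $\infty$. For $a=\omega$ the right-hand side is $f'(z)^2T(f(z))+\frac c{12}S_f(z)$, where $S_f$ is the Schwarzian derivative.

A *pair* $x=(f,g)$ consists of univalent maps $f=\lambda z+\cdots$ on $\mathbb D=\{|z|<1\}$ and $g=\rho z+\cdots$ on $\{|z|>1\}\cup\{\infty\}$, with disjoint images and $1\le\rho\le2$. Let $\mathcal N$ be the set of pairs that extend to smooth embeddings of the closed disks with disjoint images. Every pair is a coefficientwise limit of the pairs $(rf(rz),rg(z/r))\in\mathcal N$ as $r\uparrow1$. The *amplitude* of $x$ is the injective map

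$$A(x)=U(g)^{-1}U(f):W\to\overline W .$$

Its matrix entries are polynomials in $\lambda$, $\rho^{-1}$ and the coefficients of $g$ and of $f^0=f/\lambda$.

We use the following classical estimates [D], which hold uniformly over all pairs. Each coefficient of $f^0$ and of $g$ is bounded, $|f|\le8$, $|\lambda|\le8$, and

$$\frac{|z|}4\le|f^0(z)|\le\frac1{(1-|z|)^2},\qquad\Big|\frac{zf'}f\Big|\le\frac2{1-|z|},\qquad|S_f|\le\frac6{(1-|z|)^2}.\tag{1.2}$$

Moreover $|f^0(z)-f^0(y)|\ge|z-y|(1-|z|)^2/64$. Each derivative of $f^0$, and also $1/(f^0)'$, is bounded by a constant times a power of $(1-|z|)^{-1}$.

**Lemma 1.1.** *Let $w\in W$ and $a^1,\dots,a^k\in V$, where $k\ge0$. There are constants $C_m$, and an exponent $p$ independent of $m$, such that for all pairs $x$,*

$$|P_mA(x)\,a^1_{(n_1)}\cdots a^k_{(n_k)}w|_m\le C_m(1+\max|n_i|)^p,\tag{1.3}$$

$$|P_mA(x)T(z)w|_m\le C_m(1-|z|)^{-2}\qquad(\tfrac12\le|z|<1).\tag{1.4}$$

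*Proof.* The map $P_mU(g)^{-1}$ involves only degrees at most $m$ and has bounded entries. Also $U(f)=\lambda^dU(f^0)$. By (1.1), each entry of $P_mA(x)Y(a^1,z_1)\cdots Y(a^k,z_k)w$ is therefore the expansion in $1>|z_1|>\cdots>|z_k|>0$ of a finite sum of terms

$$\beta\cdot\lambda^{l+h_1+\cdots+h_k}\,Q(f(z_1),\dots,f(z_k)).$$

Here $\beta$ is bounded by a constant times a power of $\prod(1-|z_i|)^{-1}$, with exponent independent of $m$, and

$$Q=\langle w',Y(b^1,\zeta_1)\cdots Y(b^k,\zeta_k)\tilde w\rangle .$$

The vectors $b^i\in V_{h_i}$ and $\tilde w\in W(l)$ range over finite sets independent of $m$, and $w'\in W(m')^*$ with $m'\le m$.

Write $Q=P/\Delta$, where $\Delta=\prod\zeta_i^N\prod_{i<j}(\zeta_i-\zeta_j)^N$ and $N$ is large and independent of $w'$. Then $P$ is a homogeneous polynomial of degree $m'+e$, where $e=\deg\Delta-l-\sum h_i\ge0$. The term above equals $\beta\lambda^{-e}P(f)/\Delta(f^0)$, and

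$$|\lambda^{-e}P(f)|\le C\,8^{m'}\max_i|f^0(z_i)|^e .$$

Put $M=1+\max|n_i|$ and apply Cauchy's formula on the circles $|z_i|=1-i/(2kM)$. The estimates above give (1.3).

For (1.4), we have

$$A(x)T(z)w=U(g)^{-1}\Big((f'/f)^2\sum_jf^{-j}L_j+\frac c{12}S_f\Big)\lambda^dU(f^0)w .$$

On a component of degree $l$, only the indices $l-m\le j\le l$ contribute to $P_m$. For these indices $\lambda^lf(z)^{-j}$ is bounded when $|z|\ge\frac12$. Now use (1.2). ∎

Let $w$ and the $a^i$ run through bases. This gives countably many sequences $(C_m)$. By a diagonal choice, there are $\epsilon_m>0$ with $\sum\epsilon_m^2C_m^2<\infty$ for each of them. Put

$$|\xi|^2=\sum_m\epsilon_m^2|P_m\xi|_m^2,\qquad\|w\|_\infty=\sup_{x\in\mathcal N}|A(x)w| .$$

Let $\mathfrak B$ be the Banach space of functions $F:\mathcal N\to\overline W$ with $\sup|F|<\infty$. We identify $w\in W$ with the function $x\mapsto A(x)w$, and we define $E$ to be the closure of $W$ in $\mathfrak B$. For $\xi\in E$ we still write $A(x)\xi$ for the value at $x$.

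Replacing $f(z)$ by $f(e^{i\theta}z)$ shows that $e^{i\theta d}$ extends to a strongly continuous group of isometries of $E$. By Fejér's theorem, an element of $E$ is determined by its Fourier components. Thus $E\subset\overline W$ and $\|P_n\xi\|_\infty\le\|\xi\|_\infty$. The algebra $\mathcal Z$ acts on $E$ by bounded operators.

Let $\mathcal D$ be the space of $\xi\in E$ such that all vectors $a^1_{(n_1)}\cdots a^k_{(n_k)}\xi$ lie in $E$, with norms polynomially bounded in the $n_i$ for fixed $a^1,\dots,a^k$. By (1.3), $W\subset\mathcal D$. For a smooth function $\alpha(z)=\sum\alpha_nz^n$ from $S^1$ to a finite-dimensional subspace of $V$, the *smeared vertex operator*

$$Y(\alpha)=\sum_n(\alpha_n)_{(n)}$$

maps $\mathcal D$ to $\mathcal D$. We put $T(X)=Y(X\omega)$ for $X\in C^\infty(S^1)$.

For $\xi\in\mathcal D$ and homogeneous $a$, we have $l^j\|a_{(n)}P_l\xi\|_\infty\le\|a_{(n)}d^j\xi\|_\infty$ for all $j$. Consequently

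$$\xi=\sum_lP_l\xi,\qquad Y(\alpha)\xi=\sum_lY(\alpha)P_l\xi\quad\text{in }E,\tag{1.5}$$

uniformly for $\alpha$ in bounded sets.

For $x\in\mathcal N$ define the *anomaly*

$$\kappa(x,X)=\frac1{2\pi i}\oint_{S^1}X(z)\Big(\frac c{12}S_f(z)+Z\,\frac{f'(z)^2}{f(z)^2}\Big)dz\in\mathcal Z .$$

When $X$ is a Laurent polynomial, this is a residue and is defined for all pairs. From now on we fix $s>2$ and write $\|X\|_s$ for the norm in the Hölder space $C^s$.

**Lemma 1.2.** *We have $\|\kappa(x,X)\|\le C\|X\|_s$ uniformly in $x$, and $\|T(X)w\|_\infty\le C_w\|X\|_s$ for $w\in W$.*

*Proof.* By (1.2) and (1.4), it suffices to bound $\oint X\varphi\,dz$ for $\varphi$ holomorphic in $0<|z|<1$, smooth up to $S^1$, and satisfying $|\varphi|\le(1-|z|)^{-2}$ for $|z|\ge\frac12$.

By Jackson's theorem, $X=\sum_{j\ge0}Q_j$, where $Q_j$ is a Laurent polynomial with exponents in $[-2^j,2^j]$ and $\sup_{S^1}|Q_j|\le C2^{-js}\|X\|_s$. On the circle $|z|=1-2^{-j-1}$, the maximum principle gives $|Q_j|\le2\sup_{S^1}|Q_j|$. Moving the contour to this circle bounds the $j$-th integral by $C2^{j(2-s)}\|X\|_s$, which is summable. ∎

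## 2 The Banach completion and the diffeomorphism group

Let $G$ be the universal cover of $\mathrm{Diff}_+(S^1)$. It is a convex set of maps $\mathbb R\to\mathbb R$. A *real field* is a function $X\in C^\infty(S^1)$ with $X(z)/iz$ real. It is *polynomial* if it is a Laurent polynomial. The *velocity* of a smooth path $\gamma_t$ in $G$ is the real field $X_t=\partial_t\gamma_t/\partial_z\gamma_t$.

The group $G$ acts on $\mathcal N$ by reparametrizing the inner boundary. Given $x=(f,g)$ and $\gamma$, extend $\gamma$ to a diffeomorphism $\Phi$ of $\overline{\mathbb D}$ fixing $0$. Let $q$ be the quasiconformal map that is conformal off $f(\overline{\mathbb D})$, makes $q\circ f\circ\Phi$ holomorphic, and satisfies $q(0)=0$ and $q(\zeta)=\zeta+O(1)$ at $\infty$. Put

$$x\gamma=(q\circ f\circ\Phi,\ q\circ g).$$

If $\bar\partial\Phi$ vanishes to infinite order on $S^1$, then $q$ is a smooth diffeomorphism, so $x\gamma\in\mathcal N$. Since smooth curves are removable for continuous holomorphic functions, $x\gamma$ is independent of $\Phi$ and $(x\gamma)\gamma'=x(\gamma\gamma')$. This is conformal welding, as in [K].

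We use the theorem of Ahlfors and Bers [AB]: a normalized quasiconformal map depends holomorphically on its Beltrami coefficient in $L^\infty$, locally uniformly on the plane.

**Lemma 2.1.** *Let $x_t=x\gamma_t$ and $w\in W$. In each degree,*

$$\frac d{dt}A(x_t)w=A(x_t)T(X_t)w-\kappa(x_t,X_t)A(x_t)w .\tag{2.1}$$

*Proof.* By the group property we may take $t=0$ and $\gamma_0=\mathrm{id}$. Choose a smooth family $\Phi_t$ with $\Phi_0=\mathrm{id}$, and put $v=\partial_tq_t|_{t=0}$. Then $v$ is continuous, holomorphic off $f(\overline{\mathbb D})$, bounded at $\infty$, and

$$\dot g=v\circ g,\qquad\dot f=v\circ f+f'\dot\Phi .$$

The function $u=\dot f\circ f^{-1}=u_0\zeta+\cdots$ is holomorphic in $f(\mathbb D)$ and continuous up to the boundary curve $\Gamma$. On $\Gamma$ we have $u-v=(f'X)\circ f^{-1}$.

Matrix entries of $T(\zeta)$ are Laurent polynomials. The definition of $U$ and Cauchy's theorem therefore give

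$$\dot A=U(g)^{-1}\frac1{2\pi i}\oint_\Gamma(u-v)(\zeta)\big(T(\zeta)-Z\zeta^{-2}\big)\,d\zeta\ U(f).$$

The term containing $Z$ replaces $u_0L_0$ by $u_0d$. Substituting $\zeta=f(z)$ and using (1.1), we obtain (2.1). ∎

For polynomial $X$, Liouville's theorem identifies $v$, and the variation of the pair is

$$\dot f=f'X+v\circ f,\quad\dot g=v\circ g,\quad v=\sum_{j\ge1}v_j\zeta^{1-j},\quad v_j=-\mathrm{Res}_{z=0}\,Xf'^2f^{j-2}.\tag{2.2}$$

The sum is finite. In this case (2.1) is a polynomial identity in the coefficients, so it holds for all pairs.

For a path with $\gamma_0=\mathrm{id}$, define an operator on $\mathfrak B$ by

$$(R_tF)(x)=\exp\Big(\int_0^t\kappa(x\gamma_\tau,X_\tau)\,d\tau\Big)F(x\gamma_t).$$

Concatenation of paths corresponds to composition of operators. By Lemma 1.2,

$$\|R_t^{\pm1}\|\le\exp\Big(C\int_0^t\|X_\tau\|_s\,d\tau\Big).$$

By (2.1) and (1.5),

$$R_t\xi-\xi=\int_0^tR_\tau T(X_\tau)\xi\,d\tau\qquad(\xi\in\mathcal D).\tag{2.3}$$

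This holds first at each point $x$. It shows that $t\mapsto R_t\xi$ is continuous for all $\xi\in E$. The integrand is therefore continuous in norm, and (2.3) holds in $\mathfrak B$.

**Lemma 2.2.** *Up to a nonzero scalar, $R_1$ depends only on $\gamma_1$.*

*Proof.* The anomaly depends on $W$ only through $c$ and $\mathcal Z$. We may thus compute it in the Virasoro module induced from $\mathcal Z$, with $L_0$ acting on $\mathcal Z$ by $Z$. Let $e=1\in\mathcal Z$ be the generator. Since $P_0A(x)e=e$, formula (2.1) gives $\kappa(x,X)e=P_0A(x)T(X)e$.

Take a two-parameter family in $G$, with velocities $X$ and $\tilde X$ in the parameters $t$ and $\sigma$. Applying (2.3) to $T(X)e$ and $T(\tilde X)e$, we find

$$\big(\partial_\sigma\kappa(X)-\partial_t\kappa(\tilde X)\big)e=P_0A\Big([T(\tilde X),T(X)]+T(\partial_\sigma X-\partial_t\tilde X)\Big)e .$$

We have $\partial_\sigma X-\partial_t\tilde X=\tilde XX'-X\tilde X'$. By the Virasoro relations, the right-hand side is the scalar $\frac c{24\pi i}\oint\tilde X'''X\,dz$ times $e$. This scalar does not depend on $x$. Since $G$ is convex, Green's theorem completes the proof. ∎

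We obtain a projective representation $R$ of $G$ on $\mathfrak B$.

Suppose that $\gamma$ is close to the identity in $C^s$. In the angular coordinate put $\eta=\gamma^{-1}-\mathrm{id}$. The path $\gamma_t=(\mathrm{id}+t\eta)^{-1}$ ends at $\gamma$ and has velocity $-\eta\circ\gamma_t$, whose $C^s$ norm is $O(\|\gamma-\mathrm{id}\|_s)$. For the representative of $R(\gamma)$ given by this path, (2.3) and Lemma 1.2 yield

$$\|R(\gamma)^{\pm1}\|\le e^{C\|\gamma-\mathrm{id}\|_s},\qquad\|R(\gamma)w-w\|_\infty\le C_w\|\gamma-\mathrm{id}\|_s .\tag{2.4}$$

**Proposition 2.3.** *The closure in $\mathfrak B$ of any Virasoro submodule $W_1\subset W$ is invariant under $G$. In particular, $E$ is invariant.*

*Proof.* Let $X$ be a polynomial real field with flow $\phi_t$. We first show that there is $\delta>0$ such that, for all $w\in W$ and real $|t|<\delta$,

$$R_tw=\sum_{n\ge0}\frac{t^n}{n!}T(X)^nw\quad\text{in }\mathfrak B .\tag{2.5}$$

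For small complex $t$, the flow is defined on $\frac14\le|z|\le2$. Choose a smooth radial function $\chi$ equal to $0$ for $|z|\le\frac13$ and to $1$ for $|z|\ge\frac12$. Put $\Psi_t=z+\chi\cdot(\phi_{-t}(z)-z)$. Choose $\delta$ so that for $|t|<\delta$ this is an embedding of $\overline{\mathbb D}$ whose image contains a neighborhood of $\frac12\overline{\mathbb D}$. We also require its Beltrami coefficient, which is holomorphic in $t$, to have norm at most $\frac12$.

Given $x=(f,g)$, let $q_t$ be the normalized quasiconformal map with the Beltrami coefficient of $\Psi_t\circ f^{-1}$ on $f(\mathbb D)$ and zero elsewhere. Put

$$f_t=q_t\circ f\circ\Psi_t^{-1},\qquad g_t=q_t\circ g .$$

Since $\Psi_t$ is the identity near $0$, the coefficients of $f_t$ and $g_t$ are holomorphic in $t$. For real $t$ we have $(f_t,g_t)=x\phi_t$.

For all $|t|<\delta$, the pair $(f_t(z/2),g_t)$ lies in $\mathcal N$. Hence $|A(f_t,g_t)w|\le2^l\|w\|_\infty$ for $w\in W(l)$. For the same reason $\kappa((f_t,g_t),X)$, which involves only finitely many coefficients, is uniformly bounded. So $(R_tw)(x)$ extends holomorphically to $|t|<\delta$, with a bound independent of $x$. Its derivatives at $0$ are $A(x)T(X)^nw$ by (2.3). Cauchy's estimates give (2.5).

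Now let $G_0$ be the subgroup of $G$ preserving the closure of $W_1$. By (2.5), it contains the flows of polynomial real fields. It is closed: if $\gamma_n\in G_0$ and $\gamma_n\to\gamma$, then (2.4) gives $R(\gamma)w=\lim R(\gamma)R(\gamma^{-1}\gamma_n)w$, and similarly for $\gamma^{-1}$. Thus $G_0$ contains all flows. These generate a normal subgroup containing the center of $G$. Since $\mathrm{Diff}_+(S^1)$ is simple [Th], we get $G_0=G$. ∎

## 3 The Banach completion and the smeared vertex operators

For $\gamma\in G$ and $z\in S^1$, let $\gamma_z$ be the formal Taylor series of $\gamma(z+y)-\gamma(z)$, with derivatives taken along the circle in the coordinate $z$. The group acts on test functions by

$$(\gamma\cdot\alpha)(\gamma(z))=\gamma'(z)^{-1}U(\gamma_z)\alpha(z).$$

For $\alpha=\varphi a$ with $a$ primary of weight $h$, this is the usual action on densities of weight $1-h$.

**Theorem 3.1.** *The space $\mathcal D$ is invariant under $G$, and on $\mathcal D$ we have*

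$$R(\gamma)Y(\alpha)R(\gamma)^{-1}=Y(\gamma\cdot\alpha).$$

*If $\alpha$ and $\beta$ have disjoint supports, then $[Y(\alpha),Y(\beta)]=0$.*

*Proof.* Fix $0<r<1$ and let $x_r=(rz,z)$, so that $A(x_r)=r^d$. Write $x_r\gamma=(f,g)$. Then $g$ extends to a map conformal on $|\zeta|>r$ and smooth up to the boundary, with $g(r\gamma(z))=f(z)$ on $S^1$. By the definition of $R$, there is $B\in\mathcal Z$ such that

$$r^dR(\gamma)\xi=B\,A(f,g)\xi\qquad(\xi\in E).$$

Let $w\in W$, and let $a\in V$ have weight $h$. By (1.1) for $g$, in each degree

$$a_{(n)}A(f,g)w=\frac1{2\pi i}\oint\zeta^n\,U(g)^{-1}Y(U(g_\zeta)a,g(\zeta))U(f)w\,d\zeta ,$$

where the contour is a large circle. The integrand is holomorphic in $r<|\zeta|<\infty$ and smooth up to $|\zeta|=r$. Move the contour to that circle and substitute $\zeta=r\gamma(z)$. There we have $g_\zeta\circ(r\gamma_z)=f_z$, so $U(g_\zeta)a=r^{-h}U(f_z)U(\gamma_z)^{-1}a$. Applying (1.1) for $f$, we obtain

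$$a_{(n)}A(f,g)w=r^{n+1-h}A(f,g)\,Y(\gamma^{-1}\cdot(z^na))w .$$

Since $a_{(n)}r^d=r^{n+1-h}r^da_{(n)}$, it follows that

$$a_{(n)}R(\gamma)w=R(\gamma)Y(\gamma^{-1}\cdot(z^na))w .$$

By (1.5), this identity in $\overline W$ extends to all $w\in\mathcal D$, and it can then be iterated. Each $C^j$ norm of $\gamma^{-1}\cdot(z^na)$ grows polynomially in $n$. Hence $R(\gamma)\mathcal D\subset\mathcal D$. Summing over Fourier modes gives the covariance formula.

Finally, the commutator formula for vertex operators gives

$$[Y(\varphi a),Y(\psi b)]=\sum_{j\ge0}\frac1{j!}Y\big(\varphi^{(j)}\psi\;a_{(j)}b\big),$$

which proves locality. ∎

## 4 A Hilbert space completion and self-avoiding loops

Werner [We] constructed a measure $\mu$ on the simple closed curves in $\mathbb C$ with the following two properties.

1. A conformal bijection $D\to D'$ between plane domains, which need not be simply connected, carries the restriction of $\mu$ to curves in $D$ to its restriction to curves in $D'$.
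2. The curves surrounding $0$ that lie in $|\zeta|<r_2$ but not in $|\zeta|<r_1$ have mass $C\log(r_2/r_1)$, where $0<C<\infty$.

A curve $\Gamma$ surrounding $0$, together with an angle $\theta$, determines the conformal maps $f$ and $g$ onto its interior and exterior with $f(0)=0$, $\arg\lambda=\theta$, $g(\infty)=\infty$ and $\rho>0$. Let $\nu$ be the restriction of $\mu\otimes d\theta$ to $1\le\rho\le2$, regarded as a measure on pairs. On this set $1\le\max_\Gamma|\zeta|\le8$, so $\nu$ is finite. It is nonzero by scale invariance.

Let $\mathcal T$ be the algebra spanned by the functions $\chi(|\lambda|)P$. Here $\chi\in C_c^\infty(0,\infty)$, and $P$ is a polynomial in $\lambda^{-1}$, $\rho^{-1}$, the coefficients of $f$ and $g$, and their conjugates. The derivation $\partial_\theta$ is given by $\dot f=izf'$ and $\dot g=0$. Clearly $\int\partial_\theta F\,d\nu=0$ for $F\in\mathcal T$.

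Let $v=\sum_{j=1}^kv_j\zeta^{1-j}$ have constant coefficients, and write $(v\circ f)/f'=\sum y_nz^{n+1}$. Define a derivation $\mathcal L_v$ of $\mathcal T$ by

$$\dot g=v\circ g,\qquad\dot f=v\circ f+f'X^v,\qquad X^v=\sum_{n>0}\big(\overline{y_{-n}}\,z^{1+n}-y_{-n}z^{1-n}\big)-i(\mathrm{Im}\,y_0)z .\tag{4.1}$$

Thus $X^v$ is the unique polynomial real field for which $\dot f$ is holomorphic, $\dot f(0)=0$ and $\dot\lambda/\lambda$ is real.

**Lemma 4.1.** *For $F\in\mathcal T$ we have $\int\mathcal L_vF\,d\nu=0$.*

*Proof.* Choose $\epsilon>0$ so that $F$ vanishes unless $\Gamma$ lies in $\epsilon\le|\zeta|\le8$. For small $t$, the flow $\psi_t$ of $v$ is conformal on $|\zeta|>\epsilon/8$, and $\psi_t(\zeta)=\zeta+O(1)$. So it replaces $g$ by $\psi_t\circ g$ and preserves $\rho$. Property 1 gives

$$\int F(\psi_t\Gamma,\theta)\,d\nu=\int F\,d\nu ,$$

where only curves in $|\zeta|\ge\epsilon/2$ contribute. Since $\mathcal L_vF$ is bounded, it remains to check that the interior map varies according to (4.1). This is Schiffer's variation, and we recall the argument.

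Extend $\psi_t$ from $|\zeta|\ge\epsilon/4$ to a smooth family of diffeomorphisms of $\mathbb C$, starting at the identity and equal to the identity near $0$. The Beltrami coefficient of $\psi_t\circ f$ has compact support in $\mathbb D$. Reflect it in $S^1$, and let $\Phi_t$ be the corresponding quasiconformal map fixing $0$, $1$ and $\infty$. It preserves $\mathbb D$, is conformal near $S^1$, and depends smoothly on $t$ by [AB].

Up to a rotation, the interior map of $\psi_t\Gamma$ is $\psi_t\circ f\circ\Phi_t^{-1}$. Thus $\dot f=v\circ f+f'X$ near $S^1$, where $X$ is a real field holomorphic near $S^1$. This equation continues $X$ meromorphically to $\mathbb D$, with a pole only at $0$. By reflection $X$ is polynomial, and hence $X=X^v$. ∎

For a polynomial real field $X$, let $\delta_X$ be the derivation defined by (2.2). Put

$$\kappa_0(x,X)=\mathrm{Res}_{z=0}\,X\Big(\frac{13}6S_f+\frac{f'^2}{f^2}\Big).$$

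This is the anomaly for $c=26$ and $Z=1$.

**Proposition 4.2.** *For $F\in\mathcal T$,*

$$\int\big(\delta_XF+2\,\mathrm{Re}\,\kappa_0(x,X)\,F\big)\,d\nu=0 .$$

*Proof.* Write $\mathcal L_v=\sum(v_j\partial_j+\bar v_j\bar\partial_j)$. This defines complex derivations $\partial_j$ and their conjugates $\bar\partial_j$. Now let the $v_j$ be the functions of $f$ given in (2.2). Comparing (2.2) with (4.1), we get

$$\delta_X=\sum_j(v_j\partial_j+\bar v_j\bar\partial_j)+\vartheta\,\partial_\theta,\qquad\vartheta=\mathrm{Im}\,\mathrm{Res}\,X\frac{f'^2}{f^2},$$

where $\vartheta$ is the variation of $\arg\lambda$. By Lemma 4.1, it suffices to prove

$$2\,\mathrm{Re}\sum_j\partial_jv_j+\partial_\theta\vartheta=2\,\mathrm{Re}\,\kappa_0 .\tag{4.2}$$

The complex-linear part of (4.1) gives $\partial_jf=f'\eta_j$. Here $\eta_j$ is obtained from $f^{1-j}/f'$ by deleting the powers $z^n$ with $n\le0$ and halving the coefficient of $z$. Precomposing $f$ with $z+\epsilon\eta_j$ changes $v_j$ in the same way as replacing $X$ by $X+\epsilon(\eta_j'X-\eta_jX')$. Hence

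$$\partial_jv_j=-\mathrm{Res}\,(\eta_j'X-\eta_jX')f'^2f^{j-2}.$$

Put $K(y,z)=\sum_{j\ge1}\eta_j(y)f'(z)^2f(z)^{j-2}$. Integration by parts gives

$$\sum_j\partial_jv_j=-\mathrm{Res}\,X\cdot(2\partial_y+\partial_z)K|_{y=z}.$$

To find $K$, we sum a geometric series for $|z|\ll|y|$:

$$\sum_{j\ge1}\frac{f(y)^{1-j}}{f'(y)}f'(z)^2f(z)^{j-2}=\frac{f'(z)^2}{f'(y)}\Big(\frac1{f(y)-f(z)}+\frac1{f(z)}\Big).$$

Subtracting $\frac1{y-z}+\frac1z=\sum_{j\ge1}y^{1-j}z^{j-2}$ leaves a function holomorphic in $y$ and vanishing at $y=0$. Its coefficient of $y$ is $b(z)=z^{-2}-f'(z)^2/f(z)^2$. Therefore $K=K_1+K_2-\frac y2b(z)$, where

$$K_1=\frac{f'(z)^2}{f'(y)(f(y)-f(z))}-\frac1{y-z},\qquad K_2=\frac{f'(z)^2}{f'(y)f(z)}-\frac1z .$$

With $p_1=f''/f'$ and $p_2=f'''/f'$ evaluated at $z$, Taylor's formula gives

$$K_1=-\tfrac32p_1+\big(\tfrac74p_1^2-\tfrac23p_2\big)(y-z)+O((y-z)^2).$$

On the diagonal, the operator $2\partial_y+\partial_z$ thus sends $K_1$ to $-\frac{13}6S_f$. It sends $K_2$ to $b$, and $-\frac y2b(z)$ to $-b-\frac z2b'$. So

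$$\sum_j\partial_jv_j=\mathrm{Res}\,X\Big(\frac{13}6S_f+\frac z2b'\Big).$$

Also $\partial_\theta(f'^2/f^2)=-i(2b+zb')$, so $\partial_\theta\vartheta=-\mathrm{Re}\,\mathrm{Res}\,X(2b+zb')$. Since $\mathrm{Res}\,Xz^{-2}$ is purely imaginary, (4.2) follows. ∎

Define an inner product on $W$ by

$$\|w\|^2=\int|A(x)w|^2\,d\nu(x),$$

and let $H$ be the completion. The inner product is positive definite because each $A(x)$ is injective. Averaging over $\theta$ shows that the spaces $W(n)$ are orthogonal. Every pair is a limit of elements of $\mathcal N$, so $\|w\|\le C\|w\|_\infty$. Thus

$$W\subset\mathcal D\subset E\subset H\subset\overline W,$$

and $\mathcal Z$ acts on $H$ by bounded operators.

**Proposition 4.3.** *For every real field $X$ and every $\xi\in\mathcal D$,*

$$|\mathrm{Re}\,(\xi,T(X)\xi)|\le C\|X\|_s\|\xi\|^2 .$$

*Proof.* By (1.5) and Fourier approximation, we may assume that $\xi\in W$ and that $X$ is polynomial.

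Choose $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. Apply Proposition 4.2 to

$$F=\chi(n^{-1}\log|\lambda|)\,|P_mA(x)\xi|_m^2 .$$

The function $\delta_X\log|\lambda|=\mathrm{Re}\,\mathrm{Res}\,Xf'^2/f^2$ is bounded. The derivative of the cutoff is therefore $O(1/n)$, and we may let $n\to\infty$. Using (2.1) and summing over $m$ with the weights $\epsilon_m^2$, we obtain

$$\mathrm{Re}\,(\xi,T(X)\xi)=\mathrm{Re}\int\big\langle A(x)\xi,\ (\kappa(x,X)-\kappa_0(x,X))A(x)\xi\big\rangle\,d\nu(x).$$

The bracket is the inner product associated with $|\cdot|$. The bound of Lemma 1.2 applies to both $\kappa$ and $\kappa_0$, and it extends to all pairs by approximation. ∎

**Corollary 4.4.** *For every smooth path, $R_t$ extends to an invertible operator on $H$ with*

$$\|R_t^{\pm1}\|\le\exp\Big(C\int_0^t\|X_\tau\|_s\,d\tau\Big).$$

*Proof.* Let $\xi\in\mathcal D$ and $\xi_t=R_t^{-1}\xi$. By Theorem 3.1, $\xi_t\in\mathcal D$. Let $R'_\epsilon$ be the operator of the path $\epsilon\mapsto\gamma_t^{-1}\gamma_{t+\epsilon}$. Then

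$$\xi_{t+\epsilon}-\xi_t=-(R'_\epsilon)^{-1}(R'_\epsilon\xi_t-\xi_t).$$

So (2.3) gives $\dot\xi_t=-T(X_t)\xi_t$ in $E$, and hence in $H$. Proposition 4.3 and Gronwall's inequality bound $\|\xi_t\|/\|\xi\|$ from above and below as required. Finally, $R_t$ maps the dense subspace $\mathcal D$ onto itself. ∎

## 5 Hilbert space completions and Harish-Chandra modules

A *globalization* of $W$ is a Banach space containing $W$ densely, together with a projective representation of $G$ by bounded operators, subject to one condition. The flow of each polynomial real field $X$ must be represented by a strongly continuous one-parameter group whose generator extends $T(X)|_W$.

A globalization is *$C^s$-continuous* if, whenever $\gamma_n\to\mathrm{id}$ in $C^s$, suitable representatives of the $\gamma_n$ converge strongly to the identity.

**Theorem 5.1.** *Let $V$ be a vertex operator algebra of central charge $c\in\mathbb C$, and let $W$ be a positive-energy $V$-module. Then the Hilbert space $H$ has the following properties.*

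1. *It is a globalization of $W$, and it is $C^s$-continuous for every $s>2$.*
2. *Its rotation-finite vectors are exactly the elements of $W$.*
3. *Its closed $G$-invariant subspaces are exactly the closures of the Virasoro submodules of $W$.*
4. *The dense subspace $\mathcal D$ is invariant under $G$ and under all smeared vertex operators. These operators are local and satisfy $R(\gamma)Y(\alpha)R(\gamma)^{-1}=Y(\gamma\cdot\alpha)$.*

*Proof.* Part 1 follows from Lemma 2.2, (2.3), (2.4) and Corollary 4.4. The construction of $H$ and $R$ does not depend on $s$. Part 4 is Theorem 3.1.

Rotations act by $e^{i\theta L_0}=e^{i\theta Z}e^{i\theta d}$. The eigenvalues of $Z$ are distinct modulo $\mathbb Z$, so $Z$ is a polynomial in $e^{2\pi iZ}$. Every closed rotation-invariant subspace is therefore invariant under $Z$, under $e^{i\theta d}$ and under all $P_n$. Thus it is the closure of its intersection with $W$. This proves part 2.

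If the subspace is $G$-invariant, differentiation shows that this intersection is a Virasoro submodule. The converse follows from Proposition 2.3 and Corollary 4.4. This proves part 3. ∎

**Corollary 5.2.** *Every irreducible Virasoro module with finite-dimensional $L_0$-eigenspaces, spanned by these eigenspaces, has a globalization on a Hilbert space.*

*Proof.* By Mathieu's theorem [M], such a module is a highest weight module, a lowest weight module, or an irreducible subquotient of a module of tensor densities. Theorem 5.1 covers positive energy. Negative energy follows by reflecting the circle.

On tensor densities, $G$ acts boundedly in the $L^2$ norm by change of variables. The proper irreducible subquotients are the trivial module and the Laurent polynomials modulo constants. They are realized on $\mathbb C$ and on $L^2(S^1)/\mathbb C$. ∎

**Remark 5.3.** Proposition 4.3 has an algebraic reading. Every positive-energy module has an inner product, with orthogonal homogeneous subspaces, for which $L_n^*-L_{-n}$ is bounded, with norm $O((1+|n|)^s)$ for every $s>2$. This inner product involves choices. We do not claim that an invariant bilinear form on $W$, or the operator attached to a pair of pants, is bounded with respect to it.

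## 6 The optimal regularity

We now show that the exponent in Theorem 5.1 cannot be lowered, even if the Hilbert space is replaced by any Banach space.

**Theorem 6.1.** *Let $W\ne0$ be a positive-energy module with $c\notin[0,\infty)$. Then no globalization of $W$ is $C^s$-continuous for any $s<2$.*

*Proof.* Suppose that a globalization $\pi$ is $C^s$-continuous. We may assume $1<s<2$. Apply the uniform boundedness principle to sequences $\gamma_n\to\mathrm{id}$ and to their inverses. It shows that

$$k(\gamma)=\|\pi(\gamma)\|\,\|\pi(\gamma)^{-1}\|$$

is bounded on a $C^s$-neighborhood of the identity. The function $k$ is well defined and submultiplicative.

For $N\ge1$, the operators

$$e=\frac{L_N}N,\qquad e'=\frac{L_{-N}}N,\qquad\hat h=\frac{L_0}N+\frac c{24}\Big(N-\frac1N\Big)$$

span a copy of $\mathfrak{sl}_2$. The corresponding real fields give a homomorphism from the universal cover $S$ of $SL_2(\mathbb R)$ to $G$. A product of three one-parameter groups gives a strongly continuous local lift of $\pi$ to $S$. Continuous local multipliers of a semisimple group are trivial [Ba], so $\pi$ lifts to a strongly continuous representation $\pi_N$ of $S$.

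On $W$, the generators of $\pi_N$ differ from the operators $T(X)$ by scalars. They preserve $W$, so $W$ consists of smooth vectors. The bracket relations then force the derived action to be the one given by $e$, $e'$ and $\hat h$.

Let $X_{N,\beta}=(e^{i\beta}z^{1+N}-e^{-i\beta}z^{1-N})/N$ for real $\beta$. Its flow is the $N$-fold lift of a Möbius flow. Hence

$$\|\exp(tX_{N,\beta})-\mathrm{id}\|_s\le C|t|N^{s-1}\qquad(|t|\le1).$$

Dividing the time interval into $O(N^{s-1})$ pieces, we get $k(\exp(tX_{N,\beta}))\le\exp(CN^{s-1})$.

Rotation through $\pi/N$ conjugates this flow to its inverse, and $k$ is bounded on these rotations. So $\|\pi_N(\exp(tX_{N,\beta}))\|$ satisfies a bound of the same form. These one-parameter subgroups generate $S$. For each fixed $\sigma\in S$ we conclude that

$$\|\pi_N(\sigma)\|\le e^{o(N)}.\tag{6.1}$$

Choose an $L_0$-eigenvector $w\neq0$ of weight $h$ in the lowest nonzero degree of $W$. Then $ew=0$ and $\hat hw=h_Nw$, where

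$$h_N=\frac hN+\frac c{24}\Big(N-\frac1N\Big).$$

The central elements $\exp(\pm2\pi i\hat h)$ multiply $w$ by $e^{\pm2\pi ih_N}$. By (6.1), $c$ is real.

Take a continuous functional with value $1$ at $w$, and average it against $e^{i\theta(L_0-h)}$ over $0\le\theta\le2\pi$. We obtain a continuous functional $w'$, independent of $N$, with $\langle w',e'^{\,n}w\rangle=\delta_{n,0}$.

The vector $w$ is an eigenvector of $\hat h$ and of the Casimir operator. Its matrix coefficients therefore satisfy an elliptic equation on $S$ and are real analytic. Their Taylor series are those of the lowest weight $\mathfrak{sl}_2$-module of weight $h_N$, and so

$$\langle w',\pi_N(\exp t(e-e'))w\rangle=(\cosh t)^{-2h_N}.$$

Taking $t=1$ in (6.1) gives $c\ge0$, a contradiction. ∎

The endpoint $s=2$ is not decided by these arguments.
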